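\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\fin{\hfill$\blacksquare$}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[The critical dimension for Gelfand-type problems]
{The critical dimension for Gelfand-type problems in random walk spaces and Dirichlet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the extremal solution $u^*$ of the problem
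$$
\left\{\begin{array}{ll} Lu=\lambda f(u)\quad&\hbox{in }\Omega,\\[4pt] u=0&\hbox{outside }\Omega,\end{array}\right.
$$
where $f$ is any positive, non-decreasing, convex and superlinear $C^1$ function, and $-L$ is the Laplacian of a reversible random walk space or, more generally, the generator of a symmetric Dirichlet form. Assuming a Sobolev inequality of dimension $d$ and a Harnack inequality for the heat semigroup, we prove that $u^*$ is bounded, with a scale-invariant estimate, if $d\le 6$. No regularity of $\Omega$ is needed. The result applies to weighted graphs, uniformly elliptic operators with measurable coefficients, sub-Laplacians and jump operators with measurable kernels. The dimension $6$ is optimal: for every $N\ge7$ we construct a uniformly elliptic operator in a ball of $\R^N$ with an unbounded extremal solution, and uniformly elliptic weights on $\Z^N$ for which the estimate fails. Without the Harnack inequality, the optimal dimension is $4$.
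\end{abstract}

\maketitle

\section{Introduction}

In its classical form, a Gelfand-type problem asks for positive solutions of
\begin{equation}\label{classical}
\left\{\begin{array}{ll} -\Delta u=\lambda f(u)\quad&\hbox{in }\Omega,\\[4pt] u=0&\hbox{on }\partial\Omega,\end{array}\right.
\end{equation}
where $\Omega\subset\R^N$ is open and bounded, $\lambda>0$, and $f\in C^1([0,\infty))$ is such that
\begin{equation}\label{F}
f\hbox{ is non-decreasing and convex},\qquad f(0)>0,\qquad \lim_{t\to\infty}\frac{f(t)}t=\infty .
\end{equation}
The model case $f(t)=e^t$ comes from the theory of thermal explosion \cite{Gel}. There is a parameter $\lambda^*\in(0,\infty)$ below which \eqref{classical} has a minimal bounded solution $u_\lambda$, which is stable, and above which it has no bounded solution (see \cite{Du}). The main question in the subject is whether the {\it extremal solution} $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is bounded.

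For exponentials and powers, Crandall and Rabinowitz \cite{CR} proved that it is bounded when $N\le9$, and their argument allows operators in divergence form with bounded coefficients. For $N\ge10$ it can be unbounded \cite{JL}. Brezis \cite{Bre} asked whether the threshold is the same for every $f$ satisfying \eqref{F}. Boundedness was proved by Nedev \cite{Ne} for $N\le3$, by Cabr\'e \cite{Ca} and Villegas \cite{Vi} for $N=4$, and by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} for $N\le9$ in $C^3$ domains. Erneta \cite{Er} extended the last result to Lipschitz coefficients and $C^{1,1}$ domains. For $(-\Delta)^s$, Nedev's method gives $N<4s$ \cite{RS}, and the optimal range in convex domains has been reached by Xiao \cite{Xi}.

The proofs that go beyond Nedev's range for general $f$ test the stability inequality with derivatives of $u$, so they depend on a smooth structure. Test functions that depend only on the values of $u$ need no such structure, but they have reached higher dimensions only under further hypotheses on $f$ (see \cite{CR,CSS,Ag,FF}). For general $f$, and for measurable coefficients or arbitrary open sets, we know of no earlier result beyond $N\le3$.

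Maz\'on, Molino and Toledo \cite{MMT} developed the theory of minimal and stable solutions in random walk spaces, which include weighted graphs. There the operator is bounded, and for strictly convex $f$ they obtain $u^*\le g_2^{-1}(\lambda^*)$, where $g_2^{-1}$ is the upper branch of the inverse of $t/f(t)$. No dimension appears in this bound. However, it tends to infinity as $\lambda^*\to0$, which is what happens on large balls of a lattice. Thus the counterpart of Brezis' question is whether $u^*$ has a bound that does not depend on the scale.

We answer this question in the framework of Dirichlet spaces, which contains both reversible random walk spaces and operators with measurable coefficients. The dimension $d$ is measured by a Sobolev inequality. The only other hypothesis is the Harnack inequality $P_s\le KP_t$, $s\le t\le 2s$, for the heat semigroup of the ambient space. Our main result, Theorem~\ref{main}, states that {\it if $d\le6$, then the extremal solution satisfies a scale-invariant $L^\infty$ bound, for every $f$ satisfying \eqref{F} and every $\Omega$ of finite measure.} In particular, this holds for $-\dive(A(x)\nabla\,\cdot\,)$, with $A$ measurable and uniformly elliptic, in any bounded open subset of $\R^N$, $N\le6$.

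The theorem follows from an estimate valid in all dimensions: $f(u)/(1+u)$ is bounded in $L^p$ for some $p>3$ (Theorem~\ref{higher}). The new ingredient is the test function $(u+\psi-\tau)^+$. Here $\psi$ is a truncation of $(u-\tau)^+$, averaged by the heat flow over times of order $1/f'(\tau)$. Another consequence is that, for problem \eqref{classical}, the singular set of $u^*$ has codimension greater than $6$ (Corollary~\ref{sing}). Figalli and Franceschini \cite{FF} had obtained codimension at least $2$ for general $f$, and at least $6$ under additional hypotheses on $f$.

Finally, we give examples showing that the main result is sharp. For every $N\ge7$ there is a uniformly elliptic operator in a ball of $\R^N$, smooth except at the centre, with an unbounded extremal solution (Theorem~\ref{counter}), and there is a corresponding example on $\Z^N$. Hence, for measurable coefficients, Brezis' question has a negative answer in dimensions $7$, $8$ and $9$. The Harnack inequality cannot be dropped either. The Sobolev inequality alone gives boundedness for $d\le4$ (Theorem~\ref{four}), and for no larger $d$ (Example~\ref{noH}).

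\section{Preliminaries}

\subsection{Random walk spaces and Dirichlet spaces}

A reversible random walk space $[X,\mathcal B,m,\nu]$ consists of a $\sigma$-finite measure space and a measurable family of probability measures $(m_x)_{x\in X}$ such that $dm_x(y)d\nu(x)=dm_y(x)d\nu(y)$. Writing $\nabla v(x,y)=v(y)-v(x)$, its Laplacian and its energy are
$$
\Delta_mv(x)=\int_X\nabla v(x,y)\,dm_x(y),\qquad
\E(v,\xi)=\frac12\int_X\int_X\nabla v\,\nabla \xi\,dm_x(y)\,d\nu(x).
$$
With $\F=L^2(X,\nu)$ and $L=-\Delta_m$, this is a particular case of the following notion (see \cite{FOT}).

\begin{definition}
Let $(X,\mathcal B,\nu)$ be a $\sigma$-finite measure space. Let $L\ge0$ be a self-adjoint operator in $L^2(X,\nu)$ such that each $P_t=e^{-tL}$ is given by a sub-Markov kernel $p_t(x,dy)$. Set $\F=D(L^{1/2})$, $\E(v,\xi)=\int L^{1/2}v\,L^{1/2}\xi\,d\nu$ and $\E(v)=\E(v,v)$. We call $[X,\nu,\E,\F]$ a {\it Dirichlet space}.
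\end{definition}

Each $P_t$ preserves positivity and is a contraction in $L^1$ and in $L^\infty$. Lipschitz functions vanishing at $0$ operate on $\F$, and $\F\cap L^\infty$ is an algebra. We omit $d\nu$ when there is no risk of confusion. The following standard inequalities replace the chain rule.

\begin{lemma}\label{chain}
Let $v\in\F$ and $\xi\in\F\cap L^\infty$.
\begin{itemize}
\item[(a)] If $\phi$ is Lipschitz, $\phi(0)=0$ and $\Phi(t)=\int_0^t(\phi')^2$, then $\E(\phi(v))\le\E(v,\Phi(v))$.
\item[(b)] If $\phi$ is convex, $\phi'$ is bounded and Lipschitz, $\phi(0)=\phi'(0)=0$ and $\xi\ge0$, then $\E(\phi(v),\xi)\le\E(v,\phi'(v)\xi)$.
\item[(c)] If $v\ge0$ and $\delta>0$, then $\E\big(v,\xi^2/(v+\delta)\big)\le\E(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $v_1,v_2\in\F$, $\E(v_1,v_2)$ is the limit as $t\downarrow0$ of
$$
\frac1{2t}\int_X\int_X\nabla v_1\,\nabla v_2\,p_t(x,dy)\,d\nu(x)+\frac1t\int_X(1-p_t(x,X))\,v_1v_2\,d\nu .
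$$
In the first integral we use, respectively,
\begin{align*}
(\phi(a)-\phi(b))^2&\le(a-b)(\Phi(a)-\Phi(b)),\\
(\phi(a)-\phi(b))(\alpha-\beta)&\le(a-b)(\phi'(a)\alpha-\phi'(b)\beta)&&(\alpha,\beta\ge0),\\
(a-b)\Big(\frac{\alpha^2}{a+\delta}-\frac{\beta^2}{b+\delta}\Big)&\le(\alpha-\beta)^2&&(a,b\ge0).
\end{align*}
In the second integral we use the same inequalities with $b=\beta=0$.
\end{proof}

\subsection{The Sobolev and Harnack inequalities}

Let $\Omega\in\mathcal B$ with $0<\nu(\Omega)<\infty$. The Dirichlet condition is given by a closed subspace $\F_0$ of $\F$ whose elements vanish outside $\Omega$, which is dense in $L^2(\Omega,\nu)$, and which satisfies
\begin{equation}\label{ideal}
\xi\in\F,\quad v\in\F_0,\quad|\xi|\le|v|\quad\Longrightarrow\quad\xi\in\F_0 .
\end{equation}
In a random walk space, $\F_0$ consists of all $L^2$ functions vanishing outside $\Omega$. For the other operators in the examples below, $\Omega$ is open and $\F_0$ is the closure of $C_c^\infty(\Omega)$. We write
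$$\lambda_1(\Omega)=\inf\{\E(v):v\in\F_0,\ \|v\|_{L^2}=1\}.$$

\begin{definition}
The {\it Sobolev inequality of dimension} $d>2$ holds if there is $S>0$ such that
\begin{equation}\label{S}
\|v\|_{L^{2d/(d-2)}}^2\le S\,\E(v)\qquad\hbox{for all }v\in\F_0.\tag{$S_d$}
\end{equation}
In this case we set $\kappa:=S\,\lambda_1(\Omega)\,\nu(\Omega)^{2/d}$.

The {\it Harnack inequality} holds if there is $K\ge1$ such that
\begin{equation}\label{H}
P_s\varphi\le KP_t\varphi\qquad\hbox{for all }0\le\varphi\in L^2(X,\nu)\hbox{ and }0<s\le t\le2s.\tag{$H$}
\end{equation}
\end{definition}

By H\"older's inequality, \eqref{S} implies the Sobolev inequality of any larger dimension, with the same $\kappa$. Neither $\kappa$ nor $K$ changes if $\E$ or $\nu$ is multiplied by a constant. Note that \eqref{H} does not involve $\Omega$. It compares a solution of the heat equation at one point and two times, so it follows from the usual scale-invariant parabolic Harnack inequality, applied in a cylinder of duration comparable to $t-s$.

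\begin{example}[Weighted graphs]\label{exgraph}
Consider a connected, locally finite graph with symmetric weights $w_{xy}$. It is a reversible random walk space with $\nu(\{x\})=d_x:=\sum_yw_{xy}$ and $m_x(\{y\})=w_{xy}/d_x$. Assume that $w_{xy}\ge c\,d_x$ on every edge, that $\nu(B(x,r))$ is uniformly comparable to $r^d$ for $r\ge1$, with $d>2$, and that
$$
\min_{a\in\R}\sum_{y\in B(x,r)}(v(y)-a)^2d_y\le Cr^2\sum_{y,z\in B(x,2r)}w_{yz}(v(y)-v(z))^2
$$
for all $x$, $r$ and $v$. By \cite{De}, the continuous-time parabolic Harnack inequality holds and the heat kernel is at most $Ct^{-d/2}$. Thus we have \eqref{H}, and also \eqref{S} with $S$ independent of $\Omega$ (see \cite[Theorem 2.4.2]{Da}). Since $\lambda_1(B(x,r))\le Cr^{-2}$, the constant $\kappa$ is bounded when $\Omega$ ranges over all balls. All this applies, with $d=N$, to $\Z^N$, $N\ge3$, with any weights lying between two positive constants. \fin
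\end{example}

\begin{example}[Measurable coefficients]\label{exdiv}
Let $A$ be a symmetric measurable matrix field on $\R^N$ with $\Lambda^{-1}I\le A\le\Lambda I$. If $A$ is given only in $\Omega$, we extend it by the identity. Take $\F=H^1(\R^N)$, $\F_0=H^1_0(\Omega)$ and $L=-\dive(A\nabla\,\cdot\,)$. Then \eqref{H} holds with $K=K(N,\Lambda)$ by Moser's theorem \cite{Mo}. Moreover, \eqref{S} holds with $d=N$ if $N\ge3$, and with any $d>2$ if $N\le2$. \fin
\end{example}

\begin{example}[Sub-Laplacians and jump operators]\label{exother}
For a sub-Laplacian on a Carnot group of homogeneous dimension $Q>2$, both inequalities hold, with $d=Q$ (see \cite{VSC}). They also hold, with $d=N/s$, for
$$
\E(v)=\frac12\int_{\R^N}\int_{\R^N}(v(x)-v(y))^2J(x,y)\,dx\,dy,
$$
if $J$ is symmetric, measurable and comparable to $|x-y|^{-N-2s}$, with $0<s<1$ and $N>2s$. Indeed, by \cite{CK} and scaling, the heat kernel is comparable to $\min\{t^{-N/2s},\,t|x-y|^{-N-2s}\}$. \fin
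\end{example}

\subsection{Weighted Hardy inequalities}

In Section~\ref{secex} we need the following result of Muckenhoupt \cite{Mu} and Bradley \cite{Bra}. Let $2\le q<\infty$, and let $\varrho_1\ge0$ and $\varrho_2>0$ be weights on $(0,R)$, $R\le\infty$. If $\zeta$ is locally absolutely continuous on $[0,R)$ and $\zeta(0)=0$, then
\begin{equation}\label{hardy}
\Big(\int_0^R|\zeta|^q\varrho_1\Big)^{2/q}\le H_q\sup_{0<t<R}\bigg[\Big(\int_t^R\varrho_1\Big)^{2/q}\int_0^t\frac1{\varrho_2}\bigg]\int_0^R(\zeta')^2\varrho_2 ,
\end{equation}
where $H_q$ depends only on $q$, and $H_2=4$.

\section{Gelfand-Type Problems in Dirichlet Spaces}

\subsection{Assumptions and previous results}

Throughout this section $f$ satisfies \eqref{F}, and \eqref{S} holds for some $d>2$. We assume \eqref{H} only where it is stated.

For $\varphi\in L^2(\Omega,\nu)$, let $\G\varphi\in\F_0$ be defined by $\E(\G\varphi,\xi)=\int\varphi\xi$ for all $\xi\in\F_0$. Then $\G=\int_0^\infty P_t^\Omega\,dt$, where $P_t^\Omega$ is the sub-Markov semigroup of $(\E,\F_0)$. In particular, $\G$ preserves positivity. By \cite[Theorem 2.4.2]{Da}, \eqref{S} gives $\|P_t^\Omega\|_{L^1\to L^\infty}\le C(d)(S/t)^{d/2}$. Hence, for measurable $A\subset\Omega$,
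$$
\G\chi_A\le\int_0^\infty\min\{1,\,C(d)(S/t)^{d/2}\nu(A)\}\,dt\le C(d)\,S\,\nu(A)^{2/d},
$$
and the layer cake formula yields
\begin{equation}\label{green}
\|\G\varphi\|_\infty\le C(d)\,S\int_0^\infty\nu(\{x\in\Omega:\varphi(x)>s\})^{2/d}\,ds\qquad\hbox{for }\varphi\ge0 .
\end{equation}

\begin{definition}
A {\it bounded solution} of problem $(P(\lambda f))$ is a function $0\le u\in\F_0\cap L^\infty$ such that
$$
\E(u,\xi)=\lambda\int_\Omega f(u)\,\xi\,d\nu\qquad\hbox{for all }\xi\in\F_0,
$$
that is, $u=\lambda\G f(u)$. It is {\it stable} if $\lambda\int_\Omega f'(u)\xi^2\,d\nu\le\E(\xi)$ for all $\xi\in\F_0$.
\end{definition}

The next result is classical for the Laplacian, and it was proved for random walk spaces in \cite{MMT}. The argument carries over to our setting.

\begin{proposition}\label{exist}
Let $c_1=\inf_{t\ge0}f(t)/(1+t)>0$. There is $0<\lambda^*\le\lambda_1(\Omega)/c_1$ such that $(P(\lambda f))$ has no bounded solution for $\lambda>\lambda^*$, and has a minimal bounded solution $u_\lambda$ for $0<\lambda<\lambda^*$. The solutions $u_\lambda$ are stable and non-decreasing in $\lambda$.
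\end{proposition}

\begin{proof}
Suppose that $z\ge0$ is bounded and $z\ge\lambda\G f(z)$. Then the iterates $v_0=0$, $v_{j+1}=\lambda\G f(v_j)$ increase, stay below $z$, and converge to a minimal solution. We may take $z=1$ if $\lambda$ is small, and we may take as $z$ any bounded solution with a larger parameter. So the solvable parameters form an interval, with supremum $\lambda^*>0$, and $u_\lambda$ is non-decreasing in $\lambda$. By Lemma~\ref{chain}(c) with $v=u_\lambda$ and $\delta=1$, we have $\lambda c_1\int\xi^2\le\E(\xi)$ for all bounded $\xi\in\F_0$. This gives the bound for $\lambda^*$.

If $\lambda<\lambda'<\lambda^*$ and $v=u_{\lambda'}-u_\lambda$, then by convexity
$$
\lambda'f(u_{\lambda'})-\lambda f(u_\lambda)\ge\lambda f'(u_\lambda)v+(\lambda'-\lambda)f(0)\ge\lambda f'(u_\lambda)(v+\delta)
$$
for some $\delta>0$. Lemma~\ref{chain}(c) now gives the stability inequality for bounded $\xi$. The general case follows by truncation.
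\end{proof}

The {\it extremal solution} is $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$. If it is bounded, then it is a stable bounded solution of $(P(\lambda^*f))$, by dominated convergence.

\subsection{Stability}

In this subsection $u$ is a stable bounded solution of $(P(\lambda f))$, $\lambda>0$. None of the estimates below involves $\lambda$ or $S$. Replacing $\E$ by $\lambda^{-1}\E$, which does not affect \eqref{H}, {\it we assume that $\lambda=1$.} For $t\ge0$ we define
$$
M(t)=\int_{\{u>t\}}f(u)\,d\nu,\qquad I(t)=\int_{\{u>t\}}f(u)f'(u)\,d\nu .
$$
Both functions are bounded and non-increasing, and they vanish for large $t$. If $df'$ denotes the Stieltjes measure of $f'$, Fubini's theorem gives
\begin{equation}\label{IM}
I(t)=f'(t)M(t)+\int_t^\infty M\,df' .
\end{equation}
Let $s_0>0$ be a maximum point of $t/f(t)$. The function $tf'(t)-f(t)$ is non-decreasing and vanishes at $s_0$, so
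\begin{equation}\label{s0}
f'(t)\ge f(t)/t>0\qquad\hbox{for }t\ge s_0 .
\end{equation}

We begin with Nedev's estimate \cite{Ne}, written for an arbitrary level.

\begin{lemma}\label{nedev}
For every $\tau\ge0$,
\begin{equation}\label{A}
\int_\tau^\infty fM\,df'\le2f(\tau)I(\tau).
\end{equation}
Moreover, $M(0)+I(0)\le C\nu(\Omega)$, where $C$ depends only on $f$.
\end{lemma}

\begin{proof}
Let $\phi=(f-f(\tau))^+$, which is Lipschitz on the range of $u$. For $t\ge\tau$,
$$\Phi(t)=\int_0^t(\phi')^2=f'(t)\phi(t)-\int_\tau^t\phi\,df'.$$
By stability, Lemma~\ref{chain}(a) and the equation,
$$
\int f'(u)\phi(u)^2\le\int f(u)\Phi(u)=\int f(u)f'(u)\phi(u)-\int_\tau^\infty\phi M\,df' .
$$
Hence $\int_\tau^\infty\phi M\,df'\le f(\tau)\int f'(u)\phi(u)\le f(\tau)I(\tau)$. Together with \eqref{IM}, this gives \eqref{A}.

Fix $t_2>t_1\ge s_0$ with $f(t_1)\ge4f(0)$ and $f'(t_2)=3f'(t_1)$, and set $J=\int_{t_1}^\infty M\,df'$. By \eqref{A} and \eqref{IM},
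$$2J\le I(0)\le f'(t_1)M(0)+J.$$
Therefore $J\le f'(t_1)M(0)$ and $I(0)\le2f'(t_1)M(0)$. Since $J\ge2f'(t_1)M(t_2)$, we get $M(t_2)\le M(0)/2$. Finally, $M(0)\le f(t_2)\nu(\Omega)+M(t_2)$, so $M(0)\le2f(t_2)\nu(\Omega)$.
\end{proof}

The left-hand side of \eqref{A} does not see the intervals on which $f$ is affine. The next lemma controls $M$ on the intervals where $f'$ changes little. It is the main step, and the only one that uses \eqref{H} directly.

\begin{lemma}\label{key}
Assume \eqref{H}. There is $C_0=C_0(K)$ such that, if $s_0\le\tau<T\le2\tau$ and $f'(T)\le2f'(\tau)$, then
$$
f'(\tau)\int_\tau^TM(t)\,dt\le C_0\,f(\tau)M(\tau).
$$
\end{lemma}

\begin{proof}
Set $k=f'(\tau)>0$ and
$$
w=(u-\tau)^+,\qquad y=\min\{w,T-\tau\},\qquad B=f(\tau)\int w,\qquad Y=\int f(u)\,y=\int_\tau^TM\,dt.
$$
Since $kw\le f(u)$, we have $kB\le f(\tau)M(\tau)$. So it is enough to prove that $Y\le C_0B$. On $\{u>\tau\}$ we write
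$$
D=f'(u)w-f(u)+f(\tau)=\int_\tau^u\big(f'(u)-f'(t)\big)\,dt\ge0,
$$
and we set $D=0$ elsewhere.

{\it Step 1. An averaging operator.} Let $\theta=2K/k$ and $\Gamma=\theta^{-1}\int_\theta^{2\theta}P_t\,dt$. By \eqref{H}, $P_\theta y\le K\Gamma y$. Also $\Gamma y\in D(L)$, and
\begin{equation}\label{LY}
L\Gamma y=\frac1\theta\,(P_\theta y-P_{2\theta}y)\le\frac K\theta\,\Gamma y=\frac k2\,\Gamma y .
\end{equation}
This is an averaged form of the Li--Yau inequality \cite{LY}. Let $t_0=1/(16k)$. Since $\theta/t_0=32K$, iterating \eqref{H} gives a constant $K_1=K_1(K)$ such that
\begin{equation}\label{K1}
P_{t_0}y\le K_1\Gamma y .
\end{equation}

{\it Step 2. The test function.} Let
$$\psi=\tfrac12\Gamma y,\qquad\xi=(u+\psi-\tau)^+.$$
The function $\psi$ need not vanish outside $\Omega$. However, $0\le\psi\le T-\tau\le\tau$, so $0\le\xi\le u$, and $\xi\in\F_0$ by \eqref{ideal}. By stability, Lemma~\ref{chain}(a), the equation and \eqref{LY},
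$$
\int f'(u)\xi^2\le\E(\xi)\le\E(u+\psi,\xi)\le\int\Big(f(u)+\frac k2\psi\Big)\xi .
$$
Thus the function $\Xi=\xi\,\big(f'(u)\xi-f(u)-\frac k2\psi\big)$ has non-positive integral. On $\{u>\tau\}$ we have $\xi=w+\psi$ and $f'(u)\ge k$, so
$$
\Xi\ge(w+\psi)\Big(D+\frac k2\psi-f(\tau)\Big)\ge wD+\frac k2w\psi-f(\tau)(w+\psi).
$$
On $\{u\le\tau\}$ we have $\xi\le\psi$, so $\Xi\ge-f(\tau)\psi-\frac k2\psi^2$. Consequently,
$$
\int wD+\frac k2\int w\psi\le f(\tau)\int_X(w+\psi)+\frac k2\int_X\psi^2 .
$$
Now $\int_X\psi\le\int w$, because $\Gamma$ is a contraction in $L^1$. Moreover, $\Gamma$ is self-adjoint with spectrum in $[0,1]$, and hence
$$\int_X\psi^2\le\frac14\int y\,\Gamma y\le\frac12\int w\psi.$$
We conclude that
\begin{equation}\label{gap}
\int wD+\frac k8\int w\,\Gamma y\le2B .
\end{equation}

{\it Step 3. The set where $f'(u)$ is large.} Where $f'(u)>4k$ we have $u>T$, and
$$D\ge(T-\tau)(f'(u)-2k)\ge\tfrac12\,yf'(u).$$
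Since $f(u)\le f(\tau)+f'(u)w$, it follows that $f(u)y\le f(\tau)w+2wD+4kwy$ everywhere. By \eqref{gap},
\begin{equation}\label{Y1}
Y\le5B+4k\int wy .
\end{equation}

{\it Step 4. Conclusion.} Fix $\sigma\in(\tau,T)$ and let $A=\{u>\sigma\}$. Define $\phi_j$ by $\phi_j(0)=0$ and $\phi_j'(t)=\min\{1,j(t-\sigma)^+\}$. For $r>0$ we have $P_r\chi_A\in D(L)$ and $0\le P_r\chi_A\le1$, and $\phi_j'(u)P_r\chi_A\in\F_0$ by \eqref{ideal}. By Lemma~\ref{chain}(b) and the equation,
$$
-\frac d{dr}\int\phi_j(u)\,P_r\chi_A=\E(\phi_j(u),P_r\chi_A)\le\int f(u)\,\phi_j'(u)\,P_r\chi_A\le M(\sigma).
$$
We integrate over $r\in(0,t_0)$, use $\phi_j(u)\le w$, and let $j\to\infty$. This gives
$$
\int(u-\sigma)^+\le\int w\,P_{t_0}\chi_{\{u>\sigma\}}+t_0M(\sigma).
$$
Next we integrate over $\sigma\in(\tau,T)$. Since
$$\int_\tau^T\chi_{\{u>\sigma\}}\,d\sigma=y,\qquad\int_\tau^T(u-\sigma)^+d\sigma=wy-\frac{y^2}2\ge\frac{wy}2,$$
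we obtain, using \eqref{K1} and \eqref{gap},
$$
4k\int wy\le8k\int w\,P_{t_0}y+8kt_0Y\le128K_1B+\frac Y2 .
$$
With \eqref{Y1}, this gives $Y\le(10+256K_1)B$.
\end{proof}

The two lemmas combine into an inequality that improves itself, as in Gehring's lemma \cite{Geh}.

\begin{theorem}\label{higher}
Assume \eqref{H}. There are $p=p(K)\in(3,\frac72)$ and $C=C(f,K)$ such that every stable bounded solution of $(P(\lambda f))$ satisfies
$$
\int_\Omega\Big(\frac{f(u)}{1+u}\Big)^p\,d\nu\le C\,\nu(\Omega).
$$
\end{theorem}

\begin{proof}
Let $W(t)=f(t)/t$. By \eqref{s0}, $0\le tW'=f'-W\le f'$ on $[s_0,\infty)$.

{\it Step 1.} We claim that
\begin{equation}\label{B}
\int_\tau^\infty(f'-W)^2M\,dt\le48\,C_0\,f(\tau)I(\tau)\qquad\hbox{for all }\tau\ge s_0 .
\end{equation}
Consider on $[\tau,\infty)$ the measure $\sigma=f'(\tau)\delta_\tau+df'$. For $t\ge\tau$ we have $\sigma([\tau,t])=f'(t)$ and
$$
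t\,(f'(t)-W(t))=\tau f'(\tau)-f(\tau)+\int_\tau^ts\,df'(s)\le\int_{[\tau,t]}s\,d\sigma(s).
$$
The set $A_t=\{s\in[\tau,t]:f'(t)\le2f'(s)\}$ is an interval with right endpoint $t$, and it carries at least half of the $\sigma$-measure of $[\tau,t]$. Hence the last integral is at most $2\int_{A_t}s\,d\sigma$. By the Cauchy--Schwarz inequality,
$$
(f'(t)-W(t))^2\le4f'(t)\int_{A_t}\frac{s^2}{t^2}\,d\sigma(s)\le8\int_{A_t}f'(s)\,\frac{s^2}{t^2}\,d\sigma(s).
$$
Therefore, with $T(s)=\max\{t:f'(t)\le2f'(s)\}$,
$$
\int_\tau^\infty(f'-W)^2M\,dt\le8\int_{[\tau,\infty)}\bigg[f'(s)\int_s^{T(s)}\frac{s^2}{t^2}\,M(t)\,dt\bigg]d\sigma(s).
$$
By Lemma~\ref{key}, the range $t\le\min\{T(s),2s\}$ contributes at most $C_0f(s)M(s)$ to the bracket. If $T(s)>2s$, the remaining range contributes at most
$$
f'(s)\,\frac s2\,M(2s)\le f'(s)\int_s^{2s}M\,dt\le C_0f(s)M(s),
$$
again by Lemma~\ref{key}. Finally, $\int fM\,d\sigma\le3f(\tau)I(\tau)$ by \eqref{IM} and \eqref{A}. This proves \eqref{B}.

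{\it Step 2.} For $t\ge s_0$ define
$$
\omega(t)=\int_{s_0}^t\frac{(f'-W)^2}{ff'}\,ds,\qquad Z(t)=\int_t^\infty fI\,\omega'\,ds .
$$
Observe that
\begin{equation}\label{omega}
\frac{f'}f-\frac2t\le\omega'\le\frac{f'}f .
\end{equation}
By \eqref{IM} and the upper bound in \eqref{omega},
\begin{equation}\label{two}
(f'-W)^2M\le fI\,\omega'\le(f'-W)^2M+f'(t)\int_t^\infty M\,df' .
\end{equation}
The integral of the last term over $(\tau,\infty)$ is at most $\int_\tau^\infty fM\,df'$. So \eqref{A} and \eqref{B} give
$$Z\le C_1fI,\qquad C_1=48C_0+2.$$
Let $\varepsilon=1/(2C_1)$. The function $Z$ is Lipschitz, and almost everywhere
$$
(e^{\varepsilon\omega}Z)'=e^{\varepsilon\omega}\omega'\,(\varepsilon Z-fI)\le-\tfrac12\,e^{\varepsilon\omega}fI\,\omega' .
$$
Integrating, and using Lemma~\ref{nedev},
\begin{equation}\label{improved}
\int_{s_0}^\infty e^{\varepsilon\omega}fI\,\omega'\,dt\le2Z(s_0)\le2C_1f(s_0)I(0)\le C\nu(\Omega).
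\end{equation}

{\it Step 3.} By the lower bound in \eqref{omega}, $e^{\omega(t)}\ge c\,W(t)/t$ with $c=c(f)>0$. By \eqref{two} and $M(t)\ge f(t)\nu(\{u>t\})$, we have $fI\omega'\ge t^3W(W')^2\,\nu(\{u>t\})$. Hence \eqref{improved} implies
\begin{equation}\label{last}
\int_{s_0}^\infty t^{3-\varepsilon}\,W^{1+\varepsilon}(W')^2\,\nu(\{u>t\})\,dt\le C\nu(\Omega).
\end{equation}
Let $p=3+\varepsilon$. For $t\ge s_0$, the Cauchy--Schwarz inequality gives
$$
\big(W(t)^{p/2}-W(s_0)^{p/2}\big)^2\le\frac{p^2}4\int_{s_0}^\infty s^{\varepsilon-3}\,ds\;\int_{s_0}^ts^{3-\varepsilon}\,W^{1+\varepsilon}(W')^2\,ds .
$$
We take $t=u(x)$ and integrate over $\{u>s_0\}$. By \eqref{last}, $\int_{\{u>s_0\}}W(u)^p\le C\nu(\Omega)$. On $\{u\le s_0\}$ we have $f(u)\le f(s_0)$, and the theorem follows.
\end{proof}

\subsection{Boundedness of the extremal solution}

We no longer normalize $\lambda$. By Proposition~\ref{exist},
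\begin{equation}\label{kappa}
\lambda\,S\,\nu(\Omega)^{2/d}\le\kappa/c_1\qquad\hbox{for }\lambda\le\lambda^*.
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{F}, \eqref{H} and \eqref{S} with $d\le6$ or, more generally, with $d<2p(K)$. Then $u^*$ is a stable bounded solution of $(P(\lambda^*f))$, and
$$
\|u^*\|_\infty\le C,
$$
where $C$ depends only on $f$, $d$, $K$ and an upper bound for $\kappa$. The same estimate holds for every stable bounded solution.
\end{theorem}

\begin{proof}
Let $u$ be a stable bounded solution of $(P(\lambda f))$. Fix $q\in(d/2,p)$ and write $[\varphi]_q=(\nu(\Omega)^{-1}\int_\Omega\varphi^q)^{1/q}$ for $\varphi\ge0$. By \eqref{green}, \eqref{kappa} and Chebyshev's inequality,
$$
\lambda\|\G\varphi\|_\infty\le C\kappa\int_0^\infty\min\big\{1,([\varphi]_q/s)^{2q/d}\big\}\,ds\le C\kappa\,[\varphi]_q .
$$
Let $h=f(u)/(1+u)$. For $R>0$, let $h_R=\inf_{t\ge R}f(t)/(1+t)$. We have
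$$f(u)\le f(R)+(1+\|u\|_\infty)\,h\,\chi_{\{u>R\}},$$
and $[h\chi_{\{u>R\}}]_q\le Ch_R^{1-p/q}$ by Theorem~\ref{higher}. Since $u=\lambda\G f(u)$,
$$
\|u\|_\infty\le C\kappa f(R)+C\kappa\,h_R^{1-p/q}\,(1+\|u\|_\infty).
$$
As $h_R\to\infty$ when $R\to\infty$, we can fix $R$ so that $C\kappa h_R^{1-p/q}\le1/2$. This bounds $\|u\|_\infty$. We conclude by taking $u=u_\lambda$ and letting $\lambda\uparrow\lambda^*$.
\end{proof}

\begin{corollary}\label{cor}
Let $f$ satisfy \eqref{F}.
\begin{itemize}
\item[(a)] In the graphs of Example~\ref{exgraph} with $d\le6$, the extremal solutions of all the balls $B(x,r)$ are bounded by a single constant.
\item[(b)] For the operators of Example~\ref{exdiv} with $N\le6$, the extremal solution is bounded in every open set of finite measure.
\item[(c)] The conclusion of {\rm (b)} holds for the operators of Example~\ref{exother} if $Q\le6$, respectively $N\le6s$.
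\end{itemize}
\end{corollary}

Without \eqref{H} we still have Lemma~\ref{nedev}. It gives Nedev's range $d<4$, and also the endpoint.

\begin{theorem}\label{four}
Assume \eqref{F} and \eqref{S} with $d\le4$. Then $\|u^*\|_\infty\le C(f,\kappa)$.
\end{theorem}

\begin{proof}
We may suppose that $d=4$. Let $u=u_\lambda$. Since $\int_0^t(f')^2\le f(t)f'(t)$, Lemma~\ref{nedev} gives
$$\int_0^\infty f'(t)^2\,\nu(\{u>t\})\,dt\le I(0)\le C\nu(\Omega).$$
By \eqref{green}, the Cauchy--Schwarz inequality and \eqref{kappa},
$$
\|u\|_\infty\le C\lambda S\Big(f(0)\nu(\Omega)^{1/2}+\int_0^{\|u\|_\infty}f'(t)\,\nu(\{u>t\})^{1/2}dt\Big)\le C\kappa\big(1+\|u\|_\infty^{1/2}\big).
$$
This bounds $\|u_\lambda\|_\infty$ independently of $\lambda$.
\end{proof}

Theorem~\ref{higher} also gives information on the classical problem in high dimensions.

\begin{corollary}\label{sing}
Let $N\ge10$, let $f$ satisfy \eqref{F}, and let $u^*$ be the extremal solution of \eqref{classical}. Let $\Sigma$ be the set of points of $\Omega$ near which $u^*$ is unbounded. Then $\dim_{\mathcal H}\Sigma\le N-2p<N-6$, where $p>3$ depends only on $N$.
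\end{corollary}

\begin{proof}
By Lemma~\ref{nedev} and Theorem~\ref{higher}, $f(u^*)\in L^1(\Omega)$ and $h=f(u^*)/(1+u^*)\in L^p(\Omega)$. By \cite[Theorem 1.2]{CFRS}, stable $C^2$ solutions in $B_1$ with non-negative nonlinearity satisfy $\|u\|_{H^1(B_{1/2})}\le C(N)\|u\|_{L^1(B_1)}$. This estimate passes from $u_\lambda$ to $u^*$ on every ball contained in $\Omega$. In particular, $u^*$ is a stable weak solution in $H^1_{\rm loc}(\Omega)$. By \cite[Theorem 2.4]{FF}, the superharmonic representative of such a solution is continuous with values in $(-\infty,+\infty]$. So $\Sigma=\{u^*=\infty\}$.

Fix a small $\delta>0$. Since $h^p\in L^1$, every $x\in\Omega$ outside a set of zero $\mathcal H^{N-2p+\delta p}$ measure satisfies $\int_{B_r(x)}h^p\le r^{N-2p+\delta p}$ for all small $r$ (see \cite[Section 2.4.3]{EG}). For such an $x$, let $A(r)$ be the mean of $1+u^*$ over $B_r(x)$, which is non-increasing in $r$. By the estimate from \cite{CFRS}, the quadratic mean of $1+u^*$ over $B_r(x)$ is at most $CA(2r)\le CA(r)$. The equation and H\"older's inequality then give
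$$
A(r/2)-A(r)\le Cr^{2-N}\int_{B_r(x)}h\,(1+u^*)\le Cr^\delta A(r)
$$
for small $r$. Iterating, $A$ stays bounded as $r\to0$, so $u^*(x)<\infty$. It remains to let $\delta\to0$.
\end{proof}

\section{Optimality of the dimensions. Examples}\label{secex}

In the examples we prescribe the nonlinearity $f$ and the function $M$ of the previous section, and then we find a space that realizes them. The function $f$ is almost piecewise affine, and $M$ drops sharply just before each corner of $f$.

\subsection{A one-dimensional construction}

Let $\gamma=10^{-3}$. Let $(b_j)_{j\ge-1}$ and $(\alpha_j)_{j\ge0}$ be positive sequences such that, for $j\ge0$,
\begin{equation}\label{seq}
b_j\ge2b_{j-1},\qquad e_{j+1}\le\gamma e_j,\qquad\hbox{where }e_j:=b_{j-1}b_j/\alpha_j .
\end{equation}
Set $\delta_j=\gamma b_{j-1}/b_j$. We say that a pair of functions $(f,M)$ on $[0,\infty)$ is {\it adapted} to these sequences if:
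\begin{itemize}
\item $f$ is smooth and convex, $f'(0)=b_{-1}$, $\frac12b_{-1}\le f(0)\le2b_{-1}$, and $f'=b_j$ on $[j+\delta_j,j+1]$ for $j\ge0$;
\item $M$ is locally Lipschitz, $M'<0$ almost everywhere, and $M(j)=1/\alpha_j$ and $M(j+1-\delta_{j+1})=1/(2\alpha_j)$ for $j\ge0$.
\end{itemize}
Such pairs exist, since \eqref{seq} implies $\alpha_{j+1}\ge4\alpha_j/\gamma$. By induction $f(j)\le2b_{j-1}$, and so
\begin{equation}\label{fb}
\tfrac12b_{j-1}\le f\le3b_{j-1}\qquad\hbox{on }[j-\delta_j,j+\delta_j]\cap[0,\infty).
\end{equation}
In particular, $f$ satisfies \eqref{F}, and both $1/f$ and $M$ are integrable. We write
$$d\mu=\frac{|M'|}f\,dt.$$

\begin{lemma}\label{oneD}
Let $(f,M)$ be adapted. Then, for every locally absolutely continuous $\xi$ with $\xi(0)=0$,
$$
\int_0^\infty f'\xi^2\,d\mu\le\int_0^\infty M(\xi')^2\,dt .
$$
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. Write $\xi=f\zeta$, so that $(\xi')^2=f^2(\zeta')^2+f'\,(f\zeta^2)'$. We integrate by parts on $(0,R)$ and drop the non-negative boundary term:
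$$
\int_0^RM(\xi')^2\,dt-\int_0^Rf'\xi^2\,d\mu\ge\int_0^Rf^2M(\zeta')^2\,dt-\int_0^Rff''M\zeta^2\,dt .
$$
By \eqref{hardy} with $q=2$, it is enough to show that
\begin{equation}\label{muck}
\Big(\int_t^\infty ff''M\Big)\Big(\int_0^t\frac1{f^2M}\Big)\le\frac14\qquad\hbox{for all }t>0 .
\end{equation}
By \eqref{fb}, $\int_j^{j+1}ff''M\le3e_j$, and hence $\int_j^\infty ff''M\le4e_j$. On the other hand, $M\ge1/(2\alpha_j)$ on $[0,j+1-\delta_{j+1}]$. Therefore
$$
\int_{(j-\delta_j)^+}^{j+\delta_j}\frac1{f^2M}\le\frac{16\,\delta_j\alpha_j}{b_{j-1}^2}=\frac{16\gamma}{e_j},\qquad
\int_{j+\delta_j}^{j+1-\delta_{j+1}}\frac1{f^2M}\le\frac{2\alpha_j}{b_jf(j)}\le\frac4{e_j}\le\frac{4\gamma}{e_{j+1}} .
$$
Summing, $\int_0^{j+\delta_j}(f^2M)^{-1}\le20\gamma\sum_{i\le j}e_i^{-1}\le25\gamma/e_j$. Given $t$, let $j\ge0$ be the first index with $t\le j+\delta_j$. If $t<j$, then $f''=0$ on $[t,j]$. So the product in \eqref{muck} is at most $100\gamma<1/4$.
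\end{proof}

The next lemma shows that an unbounded stable solution forces $u^*$ to be unbounded. Part (a) is the argument of Brezis and V\'azquez \cite{BV}, and part (b) uses the concave truncation of \cite{BCMR}.

\begin{lemma}\label{BVlemma}
Let $(f,M)$ be adapted, and consider a Dirichlet space in which \eqref{S} holds for some $d$. Suppose that $0\le U\in\F_0$ is unbounded and satisfies
\begin{gather}
\E(U,\xi)=\int f(U)\,\xi,\qquad\int f'(U)\,\xi^2\le\E(\xi)\qquad\hbox{for all }0\le\xi\in\F_0,\label{U1}\\
\G(\varphi(U))=\int_0^U\frac1{M(s)}\int_s^\infty\varphi\,d\mu\,ds\qquad\hbox{for all bounded continuous }\varphi.\label{U2}
\end{gather}
Then:
\begin{itemize}
\item[(a)] $(P(\lambda f))$ has no bounded solution for $\lambda\ge1$.
\item[(b)] $\lambda^*=1$ and $u^*$ is unbounded.
\item[(c)] If $z$ is a bounded solution of $(P(\lambda f))$, $\lambda\ge0$, and $0\le\varphi\in\F_0$ satisfies $\varphi=\lambda\G(f'(z)\varphi)$, then $\varphi=0$.
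\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $z$ be a bounded solution with $\lambda\ge1$, and let $\xi=(U-z)^+$. Then
$$\int f'(U)\xi^2\le\E(\xi)\le\E(U-z,\xi)\le\int(f(U)-f(z))\,\xi,$$
that is, $\int\big[f'(U)(U-z)-f(U)+f(z)\big]\xi\le0$. The bracket is non-negative by convexity. Both the bracket and $\xi$ are positive on $\{f'(U)>f'(\|z\|_\infty)\}$, which has positive measure. This is a contradiction.

(b) For $0<\lambda<1$ define $\Phi$ by $\int_0^{\Phi(t)}1/f=\lambda\int_0^t1/f$. Then $\Phi$ is bounded, $\Phi(t)\le t$, and
$$
\Phi'=\frac{\lambda f(\Phi)}f,\qquad\Phi''=\frac{\lambda f(\Phi)}{f^2}\,\big(\lambda f'(\Phi)-f'\big)\le0 .
$$
Hence $\int_s^\infty\lambda f(\Phi)\,d\mu=\int_s^\infty\Phi'|M'|\,dt\le\Phi'(s)M(s)$, and \eqref{U2} gives $\lambda\G f(\Phi(U))\le\Phi(U)$. As in Proposition~\ref{exist}, $(P(\lambda f))$ has a bounded solution. By (a), $\lambda^*=1$ and $u^*$ cannot be bounded.

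(c) By (a), $\lambda<1$. By convexity,
\begin{align*}
0&=\E(U-z,\varphi)-\lambda\int f'(z)(U-z)\varphi\\
&=\int\big[f(U)-\lambda f(z)-\lambda f'(z)(U-z)\big]\varphi\ge(1-\lambda)\int f(U)\,\varphi ,
\end{align*}
and so $\varphi=0$.
\end{proof}

\subsection{Dimensions greater than six}

\begin{theorem}\label{counter}
Let $N\ge7$. There are a smooth function $f$ satisfying \eqref{F}, a ball $\Omega\subset\R^N$ centred at the origin, and a radial function $a\in C^\infty(\R^N\setminus\{0\})$ lying between two positive constants, such that the extremal solution of
$$
\left\{\begin{array}{ll} -\dive(a(x)\nabla u)=\lambda f(u)\quad&\hbox{in }\Omega,\\[4pt] u=0&\hbox{on }\partial\Omega\end{array}\right.
$$
is unbounded.
\end{theorem}

\begin{proof}
Let $q=1000$, $b_j=q^{2j}$ and $\alpha_j=q^{(N-2)j}$. Then $e_{j+1}/e_j=q^{6-N}$, so \eqref{seq} holds because $N\ge7$. Here $\delta_j=\delta:=\gamma q^{-2}$ for all $j$.

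Choose a smooth non-decreasing function $f'$ on $\R$ with $f'=1$ on $[\delta,1]$ and $f'(t+1)=q^2f'(t)$, and set $f(t)=\int_{-\infty}^tf'$. Choose a smooth function $M$ on $\R$ with $M'<0$, $M(0)=1$, $M(1-\delta)=1/2$ and $M(t+1)=q^{2-N}M(t)$. The restrictions of $f$ and $M$ to $[0,\infty)$ form an adapted pair.

The function $v(t)=\int_t^\infty|M'|/f$ is a decreasing diffeomorphism from $\R$ onto $(0,\infty)$, and $v(t+1)=q^{-N}v(t)$. For $r=|x|>0$ we define
$$
U(x)=v^{-1}(|B_r|),\qquad a(x)=\frac{M(U(x))}{|\partial B_r|\,|\nabla U(x)|},
$$
and we let $\Omega$ be the ball centred at the origin with volume $v(0)$. Then
\begin{equation}\label{scaling}
U(x/q)=U(x)+1,\qquad a(x/q)=a(x).
\end{equation}
Since $a$ is smooth and positive away from the origin, it lies between two positive constants. Also by \eqref{scaling}, $U$ is unbounded, $|\nabla U|\le C/r$ and $f(U)+f'(U)\le C/r^2$. In particular, the restriction of $U$ to $\Omega$ belongs to $H^1_0(\Omega)$.

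The image under $U$ of the Lebesgue measure on $\Omega$ is $\mu$. For a $C^1$ function $\psi$ with bounded derivative, the flux of $-a\nabla(\psi(U))$ through $\partial B_r$ is $M(U)\psi'(U)$. Comparing it with $\int_{B_r}\varphi(U)\,dx=\int_U^\infty\varphi\,d\mu$, we obtain \eqref{U2}. Taking $\psi(t)=t$ and $\varphi=f$, we obtain the equation in \eqref{U1}.

Finally, let $\xi\in C_c^\infty(\Omega)$. On each ray from the origin we use $t=U$ as the variable. By Lemma~\ref{oneD},
$$
\int f'(U)\,\xi^2\,|\partial B_r|\,dr=\int_0^\infty f'\xi^2\,d\mu\le\int_0^\infty M(\partial_t\xi)^2\,dt=\int a\,(\partial_r\xi)^2\,|\partial B_r|\,dr .
$$
Averaging over the rays gives $\int f'(U)\xi^2\,dx\le\int a|\nabla\xi|^2\,dx$, and this extends to $H^1_0(\Omega)$ by density. Thus \eqref{U1} holds, and Lemma~\ref{BVlemma}(b) applies.
\end{proof}

\begin{remark}
For the same operator and $f(t)=e^t$, the argument of \cite{CR} shows that $u^*$ is bounded if $N\le9$. So, with measurable coefficients, the exponential no longer determines the critical dimension of the class \eqref{F}. \fin
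\end{remark}

The next example shows that Corollary~\ref{cor}(a) also fails from dimension $7$ on.

\begin{example}\label{lattice}
Let $N\ge7$, and let $a$, $f$, $q$ and $\Omega$ be as in the previous proof. Set $D=(2N+1)\sup a$, and consider on $\Z^N$ the weights
$$
w_{xy}=a\Big(\frac{x+y}2\Big)\quad\hbox{if }|x-y|=1,\qquad w_{xx}=D-\sum_{|y-x|=1}w_{xy}.
$$
They lie between two positive constants, and $d_x=D$ for all $x$. Let $\Omega_j=\Z^N\cap q^j\Omega$. As in Example~\ref{exgraph}, \eqref{H} and \eqref{S} hold with $d=N$, and $\kappa$ is bounded independently of $j$. Let $\lambda_j^*$ and $u_j^*$ be the extremal parameter and the extremal solution of $-\Delta_mu=\lambda f(u)$ in $\Omega_j$. Each $u_j^*$ is bounded by Theorem~\ref{four}, since a finite subset of $\Z^N$ satisfies the Sobolev inequality of dimension $4$ with some constant. We claim that
$$\lim_{j\to\infty}\|u_j^*\|_\infty=\infty .$$

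Suppose instead that a subsequence is bounded. The operator $-\Delta_m-\lambda_j^*f'(u_j^*)$ on $\Omega_j$ is non-negative. It is not invertible, since otherwise the implicit function theorem would give solutions for some $\lambda>\lambda_j^*$. So its kernel contains a function $\varphi_j\ge0$, $\varphi_j\ne0$.

Let $h=q^{-j}$. By \eqref{scaling}, the function $z_j(x)=u_j^*(x/h)$ solves the finite difference equation
$$
\frac1{h^2}\sum_{|y-x|=h}a\Big(\frac{x+y}2\Big)\big(z_j(x)-z_j(y)\big)=\ell_jf(z_j(x)),\qquad x\in\Omega\cap h\Z^N,
$$
with $\ell_j=Dh^{-2}\lambda_j^*$, and $\varphi_j(\cdot/h)$ solves its linearization. The numbers $\ell_j$ are bounded, because $\lambda_j^*\le\lambda_1(\Omega_j)/c_1\le Ch^2$. We extend both functions as constants on the cubes of the grid, and normalize the second one in $L^2(\R^N)$. Testing each equation with its own solution shows that their difference quotients of step $h$ are bounded in $L^2$.

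By the Kolmogorov--Riesz theorem, along a subsequence the two functions converge in $L^2$ to $z$ and $\varphi$, their difference quotients converge weakly, and $\ell_j\to\ell\ge0$. The limits belong to $H^1(\R^N)$ and vanish outside the ball $\Omega$, so they lie in $H_0^1(\Omega)$. The discrete coefficients converge to $a$ boundedly and almost everywhere. Hence we can pass to the limit in both equations, tested with functions in $C_c^\infty(\Omega)$. We find that $z\ge0$ is bounded, that $\varphi\ge0$ has norm $1$, and that
$$-\dive(a\nabla z)=\ell f(z),\qquad-\dive(a\nabla\varphi)=\ell f'(z)\varphi.$$
This contradicts Lemma~\ref{BVlemma}(c). \fin
\end{example}

\subsection{Spaces without the Harnack inequality}

Our last example shows that Theorem~\ref{four} is sharp, and hence that \eqref{H} cannot be removed from Theorem~\ref{main}.

\begin{example}\label{noH}
Let $d>4$ be a real number, and fix $\beta\ge2$ with $2/\beta<d-4$. The sequences
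$$
b_j=2^{\beta^{j+1}},\qquad\alpha_j=\gamma^{-j}b_{j-1}b_j=\gamma^{-j}b_j^{1+1/\beta}
$$
satisfy \eqref{seq}. Let $(f,M)$ be an adapted pair in which $M$ is affine between consecutive prescribed points. Take $X=\Omega=(0,\infty)$, $\nu=\mu$ and
$$\E(\xi)=\int_0^\infty M(\xi')^2\,dt,$$
defined on the space $\F=\F_0$ of locally absolutely continuous functions with $\xi(0)=0$ and $\E(\xi)<\infty$.

On $[j,j+1-\delta_{j+1}]$ we have $|M'|\le1/\alpha_j$ and $1/M\le2\alpha_j$, and the integral of $1/f$ is at most $Cb_j^{-1}\log b_j$. On $[j+1-\delta_{j+1},j+1]$ we have $f\ge b_j/2$, and the integral of $1/M$ is at most $C\alpha_j\log\alpha_{j+1}$. Summing over the intervals, we get for $t\in[j,j+1]$
$$
\mu((t,\infty))\le\frac{C\log b_j}{\alpha_jb_j},\qquad\int_0^t\frac1M\le C\alpha_j\log b_j ,
$$
with $C=C(\beta)$. Therefore
$$
\mu((t,\infty))^{\frac{d-2}d}\int_0^t\frac1M\le C(\log b_j)^2\,\gamma^{-2j/d}\,b_j^{(4+2/\beta-d)/d},
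$$
which is bounded in $j$. By \eqref{hardy}, the inequality \eqref{S} holds. In particular, $\F\subset L^2(\mu)$ and $[X,\mu,\E,\F]$ is a Dirichlet space.

The function $U(t)=t$ belongs to $\F_0$, because $M$ is integrable. Fubini's theorem gives the equation in \eqref{U1} and the formula \eqref{U2}, and Lemma~\ref{oneD} gives the inequality in \eqref{U1}. By Lemma~\ref{BVlemma}(b), the extremal solution is unbounded. \fin
\end{example}

\end{document}
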